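\documentclass[openany]{amsbook}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\del}{\partial}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\title{Invariance and universality in knot Floer homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Knot Floer homology can be computed from a grid diagram, and one would like it to be the homology of a space. Sarkar proposed such a refinement for knots in his thesis. Manolescu and Sarkar later attached a multi-filtered spectrum to every grid diagram of a link, and conjectured that it depends only on the link and a distinguished component.

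We prove their conjecture, by showing that the grid complex is rigid enough for the grid moves to lift uniquely from chain complexes to spectra. We then show that the invariant is as complicated as it could be: every finite CW complex, suitably suspended, is a wedge summand of the spectrum of some knot. In particular, every non-zero Steenrod operation acts non-trivially on the knot Floer homology of some knot, and the integral knot Floer homology of a knot in the three-sphere can contain torsion of any order.
\end{abstract}

\maketitle

\chapter{Where things stand}

Once a homology theory for knots has been made combinatorial, it is tempting to look for a space behind it. One then has to show that the space is an invariant, and that it has something to say. We settle both points for knot Floer homology. First we recall what is known.

\section{Grid homology}

Links are oriented and their components $L_1,\dots,L_\ell$ are ordered. A \emph{grid diagram} $G$ of index $n\geq2$ is a torus, cut into $n^2$ squares by $n$ horizontal and $n$ vertical circles. It carries markings $O_1,\dots,O_n,X_1,\dots,X_n$ in distinct squares, with one $O$ and one $X$ in each row and in each column. We write $H_i$ and $V_i$ for the row and the column through $O_i$.

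A \emph{state} is a set of $n$ vertices, one on each circle. A \emph{domain} from a state $x$ to a state $y$ is an integer-valued function $D$ on the squares whose values around each vertex $v$ satisfy
\begin{equation}\label{eq:corner}
D(NE)+D(SW)-D(NW)-D(SE)=[v\in x]-[v\in y],
\end{equation}
where a bracket is $1$ if its content is true and $0$ otherwise. Any two states are joined by a domain. It is unique up to adding a \emph{periodic} domain, that is, an integer combination of rows and columns. The only relation among the rows and columns is $\sum H_i=\sum V_i$.

The Maslov index $\mu$ is additive, and equals $2$ on each row and column. A domain is \emph{positive} if $D\geq0$. A positive domain is a composite of $\mu(D)$ empty rectangles \cite[Section 2.1]{MS}. Here an empty rectangle from $x$ to $y$ has its SW and NE corners in $x$, its other two corners in $y$, and no point of $x$ inside. The Maslov and Alexander gradings satisfy
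\begin{align*}
M(x)-M(y)&=\mu(D)-2\sum_iD(O_i),\\
A_k(x)-A_k(y)&=\sum_{X_i\in L_k}D(X_i)-\sum_{O_i\in L_k}D(O_i).
\end{align*}
Give each square a variable, and write $z^D$ for the monomial with exponents $D$.

\begin{thm}\cite[Theorem 4.2]{MOST}\label{thm:signs}
There is a function $s$ from empty rectangles to $\{\pm1\}$ such that the operator $\del x=\sum s(R)z^Ry$, summed over the empty rectangles $R$ from $x$ to all states $y$, satisfies
\begin{equation}\label{eq:curv}
\del^2=\sum_{i=1}^n\bigl(z^{H_i}-z^{V_i}\bigr).
\end{equation}
Any two such functions differ by changing the signs of some states.
\end{thm}

The various grid complexes arise by specializing the variables, and they compute link Floer homology \cite{MOS,MOST,OSS}. For knots, this holds over the integers as well \cite{SarSigns}.

\section{Knot Floer homotopy}

In his thesis \cite{Thesis}, Sarkar showed that the intervals of the grid poset of a knot are shellable, and proposed an invariant spectrum for the minus version of knot Floer homology. He left open the invariance of the hat version, the extension to links, and whether the spectrum contains new information. The published account \cite{SarShell} retains a PL flow category, and poses the problem of framing it.

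Manolescu and Sarkar \cite{MS} then built a framed flow category, in the sense of \cite{CJS,LS}, for every grid diagram of a link. They block the marking $O_1$, which we take to lie on $L_1$. For a domain $D$, put $\OO(D)=(D(O_2),\dots,D(O_n))$. We use only the following properties of their construction.

\begin{thm}\cite[Sections 9, 12 and 14]{MS}\label{thm:MS}
There is a framed flow category whose objects are the pairs $(x,j)$, where $x$ is a state and $j=(j_2,\dots,j_n)\in\Z^{n-1}$, graded by $M(x)+2\sum j_i$, with these properties.
\begin{enumerate}
\item The framed moduli space from $(x,j)$ to $(y,j')$ depends only on $x$, $y$ and $j-j'$. It is a union of closed subsets $\mc M(D)$, indexed by the positive domains $D$ from $x$ to $y$ with $D(O_1)=0$ and $\OO(D)=j-j'$.
\item For each point $p$ there are a positive domain $E$ and integers $N_i$ such that every $D$ with $p\in\mc M(D)$ has the form $E+\sum_{i\geq2}(a_iH_i+b_iV_i)$, with $a_i,b_i\geq0$ and $a_i+b_i=N_i$.
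\item If a broken trajectory $p_1p_2$ lies in $\mc M(D)$, then $D=D_1+D_2$ with $p_1\in\mc M(D_1)$ and $p_2\in\mc M(D_2)$.
\item For an empty rectangle $R$, the set $\mc M(R)$ is a point of sign $s(R)$.
\end{enumerate}
\end{thm}

The set $\mc M(D)$ is the image of their space $\overline{\mc M}_0(D)$. Properties (2) and (3) are read off from its stratification: $N_i$ counts the bubbles through $O_i$, and $E$ is what remains when the bubbles are removed. They use only $j\geq0$, but by (1) the same moduli spaces serve for all $j$.

The spectrum $\mc X(G)$ is the realization of the objects with $j\geq0$. It has one filtration for each component, given by $A_k(x)+\sum_{O_i\in L_k}j_i$. Collapsing the cells with $j_i=0$ and translating gives a map $U_i\colon\mc X(G)\to\Sigma^2\mc X(G)$.

Call $G$ \emph{marked} if one $O$ on each component is marked, the mark on $L_1$ being $O_1$. The cells with $j_i=0$ at all the other marks form a subspectrum $\wh{\mc X}(G)$, which for a knot is all of $\mc X(G)$. Its associated graded piece in Alexander multi-grading $h$ is written $\wh{\mc X}(G,h)$, and has homology $\wh{HFL}_*(L,h;\Z)$.

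Manolescu and Sarkar prove that $\mc X(G)$ depends only on $G$ and $O_1$ \cite[Theorem 1.1]{MS}. They conjecture that it does not depend on the grid. Their computations and those of Tao \cite{Tao} show that $Sq^2$ vanishes for every knot with at most fourteen crossings.

\section{Results}

Our first theorem is the conjecture of Manolescu and Sarkar.

\begin{thm}\label{thm:inv}
Let $G$ and $G'$ be marked grid diagrams of the same link. Then there is a multi-filtered stable homotopy equivalence $\mc X(G)\to\mc X(G')$. It commutes up to homotopy with the maps $U_i$ of the marks, and restricts to a multi-filtered equivalence $\wh{\mc X}(G)\to\wh{\mc X}(G')$.
\end{thm}

So we may write $\wh{\mc X}(L,h)$, and the Steenrod operations on $\wh{HFL}$ are invariants of a link with a distinguished component. Our second theorem says that no restriction can be placed on these spectra, even for knots.

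\begin{thm}\label{thm:univ}
For every finite pointed CW complex $Y$, there are a knot $K\subset S^3$ and integers $a$ and $d$ such that $\Sigma^dY$ is a wedge summand of $\wh{\mc X}(K,a)$.
\end{thm}

\begin{cor}\label{cor:torsion}
Every finitely generated abelian group is a direct summand of $\wh{HFK}_d(K,a;\Z)$ for some knot $K\subset S^3$ and some $d$ and $a$. For every prime $p$, every non-zero element of the mod $p$ Steenrod algebra acts non-trivially on $H^*(\wh{\mc X}(K,a);\mathbb F_p)$ for some $K$ and $a$.
\end{cor}

\begin{proof}
Take $Y$ to be a Moore space, or a large skeleton of an Eilenberg--MacLane space.
\end{proof}

Jabuka and Mark \cite{JM} found torsion in the Heegaard Floer homology of a surface times a circle. As far as we know, there was no earlier example of torsion in $\wh{HFK}$ of a knot in $S^3$, nor of a knot whose spectrum is not a wedge of Moore spectra.

Chapter \ref{ch:rigid} proves a rigidity theorem, which turns homotopy equivalences of grid complexes into equivalences of spectra. Chapter \ref{ch:moves} applies it to the grid moves. Chapter \ref{ch:univ} proves Theorem \ref{thm:univ}, and can be read on its own.

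\chapter{Gridlock}\label{ch:rigid}

An obstruction theory is most useful when all its groups vanish. We will arrange this by remembering the multiplicity of a domain in almost every square, and by recording each bubble as a segment joining $V_i$ to $H_i$.

\section{Factorizations}

\begin{defn}
A \emph{test set} is a set $Z$ of squares containing all the markings, whose complement lies in two adjacent rows and meets each column at most once. We also allow the same with rows and columns exchanged.
\end{defn}

The set of all squares is a test set. If $n=2$, it is the only one.

\begin{lem}\label{lem:finite}
A domain is determined by its endpoints and its restriction to $Z$. Only finitely many domains of a given index are non-negative on $Z$.
\end{lem}

\begin{proof}
Say the complement of $Z$ lies in two rows. Then $Z$ contains a whole row and meets every row, so a periodic domain vanishing on $Z$ is zero.

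Each of the two exceptional rows has at least two squares in $Z$, and together they have one in every column. Hence each square of $Z$ belongs to a subset $\pi\subset Z$ with one square in each row and column. Adding a row or column to $D$ raises $\mu(D)$ by two and $\sum_\pi D$ by one. So the endpoints and the index determine $\sum_\pi D$, and this bounds $D$ on $Z$.
\end{proof}

Let $P$ be the monoid of functions $Z\to\N$ which vanish at $O_1$. Let $\Lambda$ be the quotient of $\Z^Z$ by the restrictions of the periodic domains, and put $\Gamma=\Lambda\times\Z^{n-1}$. A function $E\in\Z^Z$ vanishing at $O_1$ has a \emph{class} $[E]\in\Gamma$, consisting of its image in $\Lambda$ and $\OO(E)$. Every element of $\Gamma$ is a class. Two functions have the same class exactly when they differ by an integer combination of the linearly independent functions $H_i-V_i$, $i\geq2$. By the argument just given, each class contains finitely many elements of $P$.

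Consider free abelian groups with a basis, in which each basis element has a grading $M(x)\in\Z$ and a position $\lambda(x)\in\Lambda$, and only finitely many basis elements have grading below any given bound. A formal series $\sum_{E\in P}z^Ef_E$ of maps between such groups has \emph{degree} $d$ if, whenever $y$ appears in $f_E(x)$,
\[
\lambda(x)-\lambda(y)=E\ \text{ in }\Lambda,\qquad M(y)-2\sum_iE(O_i)=M(x)+d.
\]

\begin{defn}
A \emph{factorization} is such a group $C$, with a series $\del$ of degree $-1$ satisfying $\del^2=\sum_{i\geq2}(z^{H_i}-z^{V_i})$.
\end{defn}

Chain maps and homotopies are series of degree $0$ and $1$ satisfying the usual equations. The \emph{grid factorization} $C(G)$ comes from Theorem \ref{thm:signs}, by setting the variable of $O_1$ to $0$ and the variables outside $Z$ to $1$. Its positions are chosen so that $\lambda(x)-\lambda(y)=D|_Z$ for every domain $D$ from $x$ to $y$.

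\section{Boxes}

Let $[V_i,H_i]\subset\R^Z$ be the segment joining $V_i$ to $H_i$. A \emph{box} is a convex set
\[
E+\sum_{i\geq2}N_i[V_i,H_i],\qquad E\in P,\quad N_i\in\N,
\]
and its class is $[E+\sum N_iH_i]$. Let $\mc B_\gamma$ be the union of the boxes of class $\gamma$. It is a finite cubical complex, with one cube $E+\sum_{i\in S}[V_i,H_i]$ for each pair $(E,S)$ of that class, where $S\subset\{2,\dots,n\}$.

Addition defines cellular maps $\mc B_\gamma\times\mc B_{\gamma'}\to\mc B_{\gamma+\gamma'}$. The cellular chains therefore form a $\Gamma$-graded differential algebra,
\[
\mc A=\Z[P]\otimes{\textstyle\bigwedge}(\theta_2,\dots,\theta_n),\qquad d\theta_i=z^{H_i}-z^{V_i},
\]
in which the cube $(E,S)$ is $z^E\theta_S$, of homological degree $|S|$.

Let $C$ be a factorization and let $m\in\Z^{n-1}$. Let $T_m(C)$ be the free $\mc A$-module on the pairs $(x,j)$ with $j\geq m$. Such a pair has degree $M(x)+2\sum j_i$ and position $\pos(x,j)=(\lambda(x),j)\in\Gamma$. Put
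\begin{equation}\label{eq:tot}
d(x,j)=\sum_Ez^E\bigl(\del_Ex,\,j-\OO(E)\bigr)-\sum_i\theta_i\,(x,j-e_i),
\end{equation}
omitting the pairs whose second entry is not $\geq m$. The sum is finite and preserves position. The curvature $\del^2$ cancels against the terms $d\theta_i$, so $d^2=0$. Chain maps and homotopies of factorizations induce chain maps and homotopies of these modules. We define
\[
\Hom(C,C')=\varprojlim_{m\to-\infty}\Hom_{\mc A}\bigl(T_m(C),T_m(C')\bigr),
\]
using position-preserving maps. The transition maps are surjective.

\section{Rigidity}

We now compute the endomorphisms of $C(G)$. The idea of filtering so that only Bruhat intervals remain is taken from the analysis of positive domains in \cite[Section 3]{MS}, which has a precursor in \cite{MOT}.

Cut the torus open, and let $(k,l)$ be the square in row $k$ and column $l$, for $1\leq k,l\leq n$. Row $n$ and column $n$ form the \emph{frame}, and the other squares are \emph{inner}. Draw the points on the two cut circles on the bottom and left edges. Let $r_x(k,l)$ be the number of points of $x$ below and to the left of the centre of $(k,l)$, and let $r_x(k,l)=0$ if $kl=0$. Then $r_x-r_y$ is the domain from $x$ to $y$ which vanishes on the frame.

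Call a function $g$ \emph{supermodular} if $g(k,l)+g(k',l')\geq g(k,l')+g(k',l)$ whenever $k<k'$ and $l<l'$. The functions $r_x$ are exactly the supermodular integer functions on $\{0,\dots,n\}^2$ which equal $\min(k,l)$ on the boundary. The smallest one belongs to the antidiagonal state $\omega$.

\begin{lem}\label{lem:monge}
Let $g$ be a supermodular integer function on the inner squares, and let $Y$ be the set of states $y$ with $r_y\leq g$ on these squares. Consider the complex spanned by $Y$, whose differential counts with signs the empty rectangles avoiding the frame. If $Y$ has more than one element, this complex is acyclic.
\end{lem}

\begin{proof}
We first show that $Y$ has a largest element, by a min-plus argument of the kind used in \cite{Pfl}. Extend $g$ to the two points $(0,n)$ and $(n,0)$ by zero. For $0\leq k,l\leq n$ put
\[
g^*(k,l)=\min_{(p,q)}\bigl(g(p,q)+(k-p)_++(l-q)_+\bigr),
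\]
where $(p,q)$ ranges over the extended domain. For $y\in Y$ we have $r_y\leq g^*$, since $r_y$ increases by $0$ or $1$ at each step. Also $g^*\leq g$ and $g^*\leq\min(k,l)$. So $g^*=\min(k,l)$ on the boundary.

Let $k<k'$ and $l<l'$, and let $(p,q)$ and $(p',q')$ attain the minima for $(k,l)$ and $(k',l')$. Estimate $g^*(k,l')$ using $(\min(p,p'),\max(q,q'))$, and $g^*(k',l)$ using $(\max(p,p'),\min(q,q'))$. Both points lie in the extended domain. The supermodularity of $g$ and the convexity of $t\mapsto t_+$ now show that $g^*$ is supermodular. Hence $g^*=r_w$ for a state $w$, and $Y=\{y:r_y\leq r_w\}$.

Since $w\neq\omega$, there is a column $l<n$ such that the points of $w$ on its two sides ascend from left to right. For a state $y$, let $y^\uparrow$ and $y^\downarrow$ be obtained by putting these two points in ascending and in descending order. Their functions differ from $r_y$ only in column $l$, where $r_{y^\downarrow}\leq r_y$ and
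\[
r_{y^\uparrow}(k,l)=\min\bigl(r_y(k,l-1)+1,\ r_y(k,l+1)\bigr).
\]
As $w=w^\uparrow$, the set $Y$ is closed under both operations. Filter by the sum of $r_y$ outside column $l$. The surviving differential is $y^\uparrow\mapsto\pm y^\downarrow$, which is acyclic.
\end{proof}

\begin{thm}\label{thm:rigid}
For every test set, the homology of $\Hom(C(G),C(G))$ is $\Z$, in degree zero.
\end{thm}

\begin{proof}
Call the complex $\mc E(Z)$. It is spanned, with infinite sums over $j$ allowed, by symbols $(x,j,D,S)$. Here $D$ is a domain from $x$ to some state $y$, with $D(O_1)=0$ and $D\geq0$ on $Z$. The symbol sends $(x,j)$ to $z^D\theta_S\,(y,j-\OO(D)-\sum_{i\in S}e_i)$ and kills the other generators. Its degree is $-\mu(D)-|S|$. Each term of the differential does one of four things:
\begin{itemize}
\item it attaches an empty rectangle to the end of $D$;
\item it attaches an empty rectangle to the beginning of $D$;
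\item it adds an element to $S$;
\item it removes some $i$ from $S$ and adds $H_i$ or $V_i$ to $D$.
\end{itemize}
If $Z\subset Z'$, then $\mc E(Z')$ is a subcomplex of $\mc E(Z)$. Write $\mc E$ for the complex of the full test set. By symmetry, we assume that the complement of $Z$ lies in two rows.

Suppose first that it lies in a single row. Cut the torus so that this is row $n$ and $O_1$ lies in column $n$. Filter lexicographically by the pair
\[
\Bigl(|S|+2\sum_{\text{frame}}D,\ \sum r_x\Bigr).
\]
By Lemma \ref{lem:finite} this filtration is finite in each degree. The only terms which preserve it attach a rectangle avoiding the frame to the end of $D$. So the associated graded complex is a product of \emph{pieces}, one for each choice of $x$, $j$, $S$ and the values of $D$ on the frame. In a piece, $D=r_x-r_y+a_k+b_l$ with fixed numbers $a_k$ and $b_l$. Lemma \ref{lem:monge} applies with $g=r_x+a_k+b_l$. Thus a piece is acyclic unless it is a single symbol, in which case $y=\omega$.

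Consider such a symbol. Then $D$ vanishes on each square $(k,n-k)$, for otherwise raising $r_\omega$ by one at that square would give a second symbol in the piece. Now apply (\ref{eq:corner}) at each of the $n-2$ points of $\omega$ which lie between two of these squares. It shows that $x$ contains the point, and that $D$ vanishes on all four squares around it. So $x$ is either $\omega$ or the state obtained by exchanging its first and last points. In the latter case the corner square $\delta=(n,n)$ is a domain from $x$ to $\omega$.

It follows that $D-\epsilon\delta$ is periodic, where $\epsilon=0$ in the first case and $\epsilon=1$ in the second. The squares on which we know it to vanish connect all the inner rows and columns. Hence
\begin{equation}\label{eq:single}
D=\alpha\,(\text{row }n)+\beta\,(\text{column }n)+\epsilon\delta.
\end{equation}
Row $n$ and column $n$ each have a square of $Z$ other than $\delta$, so $\alpha,\beta\geq0$.

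\textbf{Case 1:} $Z$ is the full test set. Put $O_1$ in the corner $\delta$. By (\ref{eq:single}), the one-symbol pieces are exactly the symbols $(\omega,j,0,S)$. Projection onto these is a chain map, and its kernel is acyclic. The quotient consists of the functions $\varphi\colon\Z^{n-1}\to\bigwedge(\theta_2,\dots,\theta_n)$, and by (\ref{eq:tot}) its differential is
\[
(d\varphi)(j)=\sum_i\theta_i\bigl(\varphi(j-e_i)-\varphi(j)\bigr).
\]
This is the cubical cochain complex of $\R^{n-1}$, which proves the theorem for $\mc E$.

\textbf{Case 2:} The complement of $Z$ lies in one row. The quotient $\mc E(Z)/\mc E$ consists of the pieces with a negative value on the frame. By (\ref{eq:single}) none of these is a single symbol, so the quotient is acyclic.

\textbf{Case 3:} The complement of $Z$ meets two adjacent rows. Let $Z_1$ and $Z_2$ be obtained by adding one or the other row to $Z$. By (\ref{eq:corner}), the difference between the values of a domain in the upper and the lower row takes at most two consecutive values. So it is everywhere non-negative or everywhere non-positive. Each column has a square of $Z$ in one of the two rows. Hence a domain which is non-negative on $Z$ is non-negative on $Z_1$ or on $Z_2$. This gives
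\[
\mc E(Z)/\mc E=\mc E(Z_1)/\mc E\oplus\mc E(Z_2)/\mc E,
\]
which is acyclic by Case 2.
\end{proof}

\section{From complexes to spectra}

Let $\mc C$ be the topological category with object set $\Gamma$, in which the space of morphisms from $\gamma$ to $\gamma'$ is $\mc B_{\gamma'-\gamma}$. A \emph{module} is a diagram of spectra indexed by $\mc C$. Mapping spectra and limits are always taken in the derived sense.

Let $C$ be a factorization. Suppose we have a framed flow category whose objects are the graded pairs $q=(x,j)$, together with continuous maps
\[
\phi\colon\mc M(q,q')\to\mc B_{\pos(q)-\pos(q')},\qquad\phi(p_1p_2)=\phi(p_1)+\phi(p_2).
\]
We require $\phi$ to land in the skeleton of dimension $\dim\mc M(q,q')$, and all the data to be invariant under translation of $j$.

Recall from \cite[Section 3]{LS} that the realization of a framed flow category has one cell $e(q)$ for each object. The boundary of $e(q)$ contains copies of $\mc M(q,q')\times e(q')$. These are attached by projection to $e(q')$, and the rest of the boundary goes to the basepoint.

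For $\gamma\in\Gamma$, repeat this construction with the spaces $\mc B_{\gamma-\pos(q)}\times e(q)$, using the objects with $j\geq m$ and the attaching maps
\[
(b,p,w)\longmapsto(b+\phi(p),w),\qquad p\in\mc M(q,q'),\ w\in e(q').
\]
These agree on overlaps because $\phi$ is additive. The result is a CW spectrum $\mathbf C_m(\gamma)$ which is bounded below. Addition of boxes makes $\mathbf C_m$ a module with cellular structure maps, built from one free module for each object. Raising $m$ gives quotient maps. Together with translation, these define maps $U_i$ on $\mathbf C_0$.

\begin{defn}
The flow category, with its maps $\phi$, is a \emph{lift} of $C$ if the cellular chains of $\mathbf C_m$ are $T_m(C)$ for every $m$.
\end{defn}

\begin{lem}\label{lem:lift}
The flow category of Theorem \ref{thm:MS} is a lift of $C(G)$, for every test set.
\end{lem}

\begin{proof}
It is enough to treat the full test set, since restriction to $Z$ is additive and takes cubes to cubes.

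On each moduli space $\mc M$ we construct continuous functions $d_D\colon\mc M\to[0,2]$, one for each of the finitely many domains $D$ in Theorem \ref{thm:MS}(1), such that:
\begin{enumerate}
\item[(a)] $d_D=0$ on $\mc M(D)$;
\item[(b)] for each $p$, the domains with $d_D(p)\leq1$ lie in a single box;
\item[(c)] $d_D(p_1p_2)=\min_{D_1+D_2=D}\max\bigl(d_{D_1}(p_1),d_{D_2}(p_2)\bigr)$, an empty minimum being $2$.
\end{enumerate}
We use induction on the dimension. Formula (c) is associative, so it defines $d_D$ on $\del\mc M$. There (a) holds by Theorem \ref{thm:MS}(3), and (b) holds because a sum of boxes is a box.

Consider the closed sets $Y_D=\mc M(D)\cup\{p\in\del\mc M:d_D(p)\leq1\}$. If some of them have a common point, the corresponding domains lie in a box. This follows from (b) for a boundary point, and from Theorem \ref{thm:MS}(2) for an interior point. Choose open sets $Y_D'\supset Y_D$ with the same pattern of intersections. By Tietze's theorem, $d_D$ extends to a function which vanishes on $\mc M(D)$ and exceeds $1$ outside $Y_D'$. This completes the induction.

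Order the domains lexicographically by their values, and put
\[
\phi(p)=\int_0^1\max\{D:d_D(p)\leq r\}\,dr.
\]
The set in the integrand is non-empty by (a), and the integral depends continuously on $p$. It lies in a box by (b) and convexity. It is additive by (c), since the lexicographic maximum of a sum of sets is the sum of their maxima.

Let $(E,S)$ be a cube of $\mc B_{\pos(q)-\pos(q')}$, where $q=(x,j)$ and $q'=(y,j')$ are distinct. Then $E$ is a positive domain from $x$ to $y$, and
\[
\dim\mc M(q,q')=\mu(E)+2|S|-1\geq|S|.
\]
So $\phi$ lands in the required skeleton. Equality holds only if $E$ is an empty rectangle and $S$ is empty, or if $E=0$ and $|S|=1$. By Theorem \ref{thm:MS}(4), the cellular differential is therefore given by (\ref{eq:tot}), except that $\theta_i(x,j-e_i)$ appears with some unknown integer coefficient. The equation $d^2=0$ and (\ref{eq:curv}) force this coefficient to be $-1$.
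\end{proof}

\begin{thm}\label{thm:lifting}
Fix a grid diagram $G$ and a test set. Let $C$ and $C'$ be factorizations which are homotopy equivalent to $C(G)$, and choose a lift of each. Then there is an equivalence of modules $\mathbf C_0\to\mathbf C_0'$ which commutes up to homotopy with the maps $U_i$.
\end{thm}

\begin{proof}
For a spectrum $R$, put
\[
\mathbf H(R)=\lim_{m\to-\infty}\Map(\mathbf C_m,\mathbf C'_m\wedge R).
\]
The transition maps exist for the following reason. The module $\mathbf C'_m$ vanishes at the positions with $j\not\geq m$. So lowering $m$ in the source alone, which adds free modules at such positions, does not change the mapping spectrum.

Cellular chains identify modules over $\mc C\wedge H\Z$ with differential graded $\mc A$-modules (see \cite{Shi}). The module $T_m(C)$ is semifree, since its generators are bounded below. Hence $\pi_*\mathbf H(H\Z)$ is the homology of $\Hom(C,C')$. By Theorem \ref{thm:rigid}, it is concentrated in degree zero.

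The functor $\mathbf H$ is exact, and the stable stems $\pi_k$ are finitely generated. So $\mathbf H(\Sigma^kH\pi_k)$ has no homotopy below degree $k$. As $\mathbf C'_m$ is bounded below, it is the limit of its smash products with the Postnikov sections of the sphere $\mathbb S$. Therefore $\mathbf H(\mathbb S)$ is the limit of a tower with layers $\mathbf H(\Sigma^kH\pi_k)$, $k\geq0$, and
\[
\pi_0\mathbf H(\mathbb S)\longrightarrow H_0\Hom(C,C')
\]
is an isomorphism.

A homotopy equivalence $C\to C'$ thus lifts uniquely to $\pi_0\mathbf H(\mathbb S)$. The resulting map $\mathbf C_0\to\mathbf C_0'$ is an isomorphism on homology at every position, so it is an equivalence. Translation of $j$ fixes the chain map, and hence by uniqueness it fixes the homotopy class of the lift. This gives the statement about $U_i$.
\end{proof}

\begin{cor}\label{cor:filtered}
In this situation, the realizations of the objects with $j\geq0$ are homotopy equivalent, compatibly with the maps $U_i$. The equivalence is a filtered one, simultaneously for the functions $j_i$ and for the functions on positions given by $[E]\mapsto\sum_{X_i\in L_k}E(X_i)$.
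\end{cor}

\begin{proof}
These functions are well defined on $\Gamma$, because $H_i$ and $V_i$ each contain one $X$, on the component of $O_i$. They are non-negative on $P$. So they define a functor from $\mc C$ to a poset $\Z^N$. Left Kan extension along it replaces each $\mc B_{\gamma-\pos(q)}$ by a point. It therefore turns $\mathbf C_0$ into the realization, with its filtration by subcomplexes, and it preserves equivalences.
\end{proof}

For $C(G)$, the second family of functions gives the Alexander filtrations, up to additive constants.

\chapter{Off the grid}\label{ch:moves}

From here on, invariance is a matter of algebra. For each grid move we must find one test set over which the two factorizations are homotopy equivalent.

\section{Commutation}

Consider two adjacent rows of $G$. Suppose that the columns can be numbered cyclically so that, for some $2\leq k\leq n$, the markings of the lower row lie in columns $1,\dots,k$ and those of the upper row lie in columns $k,\dots,n+1$. Here column $n+1$ is column $1$. Exchanging the two rows gives a diagram $G'$. We call this move, and the analogous move for columns, a \emph{commutation}. It includes the usual commutations, and also allows two of the four markings to share a column.

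Let $Z$ consist of the squares just listed in these two rows, together with all the other rows. Exchanging the rows identifies $Z$ with a test set of $G'$. This identification respects rows, columns and markings.

\begin{thm}\label{thm:comm}
Over this test set, $C(G)$ and $C(G')$ are homotopy equivalent, up to an overall shift of gradings and positions.
\end{thm}

\begin{proof}
The maps below are versions of the pentagon and hexagon maps of \cite{MOST}. We derive them from (\ref{eq:curv}), which takes care of the signs. Use the same function $s$ for both diagrams, and call the two operators $\del$ and $\del'$. We set the variable of $O_1$ to zero only at the end. Write $\{a,b\}=ab+ba$.

Let $u_1,\dots,u_k$ and $v_k,\dots,v_{n+1}$ be the variables of the lower and upper rows of $G$, and let $u$ and $v$ be their products. A state has one point on the circle between the two rows. Let it lie between columns $b$ and $b+1$, where $1\leq b\leq n$. Let $\Delta$ be the diagonal operator which multiplies the state by
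\[
\prod_{l\leq b}u_l\prod_{l\leq b}v_l^{-1},
\]
the products running over the variables that exist. Let $\chi$ be the projection onto the states with $b<k$.

The two rows have two squares in column $1$. Write $\del=a_0+a_++a_-$, where $a_+$ counts the rectangles containing only the upper of these squares, and $a_-$ counts those containing only the lower. Multiplying the variables of the two squares by $t$ and $t^{-1}$ in (\ref{eq:curv}), we see that $\del_t=a_0+ta_++t^{-1}a_-$ satisfies
\[
\del_t^2=\del^2+(t-1)v+(t^{-1}-1)u.
\]
Comparing powers of $t$ gives $a_\pm^2=0$ and $\{a_0,a_-\}=u$.

From now on let $t=u/v$, so that $\del_t^2=\del^2$. A rectangle has different weights in $G$ and $G'$ only if it has an edge on the middle circle. Its weight is then multiplied by $u_l/v_l$ for each column $l$ across which the point moves to the right, and by the inverse if it moves to the left. This says that
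\[
\del'=\Delta\del_t\Delta^{-1}.
\]
Put $F=(\del_t-\del)/(t-1)=a_+-t^{-1}a_-$. Then
\begin{equation}\label{eq:F}
F\del_t=-\del F,\qquad F^2=-t^{-1}\{a_+,a_-\}=v-t^{-1}\{\del,a_-\}.
\end{equation}

Define diagonal operators $\sigma=u\Delta^{-1}$ and $\tau=t^{-1}\Delta(1+(t-1)\chi)$. Explicitly,
\[
(\sigma,\tau)=\Bigl(\prod_{l>b}u_l,\ \prod_{l\leq b}u_l\Bigr)\ \text{ if }b<k,\qquad
(\sigma,\tau)=\Bigl(\prod_{l\leq b}v_l,\ \prod_{l>b}v_l\Bigr)\ \text{ if }b\geq k.
\]
Our two maps are
\begin{align*}
g&=\frac{\sigma\del'-\del\sigma}{u-v}=(ta_+-a_-)\Delta^{-1},\\
f&=\frac{\del'\tau-\tau\del}{u-v}=u^{-1}\Delta(F+\del_t\chi-\chi\del).
\end{align*}
They anticommute with the differentials, because $\del^2=\del'^2$ is a scalar. Exchanging $G$ with $G'$, and renumbering the columns to start at column $k$, exchanges $u$ with $v$ and $\sigma$ with $\tau$. So it exchanges $f$ with $g$.

The entries of $g$ are polynomials. Indeed, a rectangle counted by $a_+$ covers columns $b+1,\dots,n+1$ of the upper row, so its weight clears the denominator of $t\Delta^{-1}$. A rectangle counted by $a_-$ covers columns $1,\dots,b$ of the lower row, so its weight clears the denominator of $\Delta^{-1}$. By symmetry, the entries of $f$ are polynomials too.

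Using (\ref{eq:F}), we find
\[
gf=v^{-1}\bigl(F^2-\{\del,F\chi\}\bigr)=1-\{\del,h\},\qquad h=v^{-1}a_+\chi+u^{-1}a_-(1-\chi).
\]
A rectangle counted by $a_+\chi$ covers columns $k,\dots,n+1$ of the upper row. One counted by $a_-(1-\chi)$ covers columns $1,\dots,k$ of the lower row. So $h$ is polynomial. By symmetry, $fg$ is also homotopic to the identity.

The monomials $u$ and $v$ are trivial in $\Lambda$, and each contains one $O$. So $t$ has trivial grading and position, and the formula for $\del'$ shows that $\Delta$ is homogeneous. After an overall shift, $f$ and $g$ have degree $0$ and $h$ has degree $1$. Multiplying $f$ and $g$ by $(-1)^M$ makes them chain maps.

For columns the argument is the same, except that $\{a_0,a_-\}=-u$ and the composites are homotopic to $-1$.
\end{proof}

\section{Stabilization}

Choose a square $X$ of $G$ containing an $X$ marking. Split its row and its column in two, so that it becomes a two by two block with centre $\rho$. Put a new marking $O_0$ in the NE square, and markings $X'$ and $X''$ in the NW and SE squares. The other markings go into the lower row or the left column. We call the resulting diagram $G^+$ a \emph{stabilization} of $G$.

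We use the full test set of $G$. Let $\psi$ be the linear map from functions on the squares of $G^+$ to functions on the squares of $G$, defined on squares as follows. It sends both $X'$ and $X''$ to $X$. It kills the other squares of $H_0\cup V_0$, and the SW square of the block. It sends every remaining square to the corresponding square of $G$. Then
\[
\psi(H_0)=\psi(V_0)=X,\qquad\psi(H_i)=H_i,\quad\psi(V_i)=V_i\quad(i\geq1).
\]
Moreover $\psi$ preserves the value at each of $O_1,\dots,O_n$, and the total value at the $X$ markings of each component.

Let $C^+$ have as basis the pairs $(x,j_0)$, where $x$ is a state of $G^+$ and $j_0\geq0$. Give them the grading $M(x)+2j_0$, and put
\[
\del(x,j_0)=\sum s(R)\,z^{\psi(R)}\,\bigl(y,\,j_0-R(O_0)\bigr).
\]
Terms with negative second entry are omitted, and the variable of $O_1$ is zero. Positions are defined by $\lambda(x,j_0)-\lambda(y,j_0-D(O_0))=\psi(D)$. This is consistent, since $\psi$ takes periodic domains vanishing at $O_0$ to periodic domains. The contributions of $H_0$ and $V_0$ to $\del^2$ cancel, so $C^+$ is a factorization.

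The map $\psi$ takes cubes onto cubes. On chains it kills $\theta_0$ and fixes the other $\theta_i$. So by Lemma \ref{lem:lift}, the objects with $j_0\geq0$ in the flow category of $G^+$, with the maps $\psi\circ\phi$, form a lift of $C^+$. The realization of its objects with $j\geq0$ is $\mc X(G^+)$.

\begin{thm}\label{thm:stab}
Up to an overall shift, $C^+$ is homotopy equivalent to $C(G)$.
\end{thm}

\begin{proof}
Again we keep the variable of $O_1$ until the end.

The two points of a state on the boundary of the row $H_0$ cut it into two rectangles. One leaves the state and the other enters it, and exactly one avoids $X'$. These rectangles avoiding $X'$ pair off the states. Such a rectangle contains $O_0$ exactly when its initial state contains $\rho$, and every state containing $\rho$ is the initial state of one. They therefore pair off all the basis elements of $C^+$ except the elements $(x\cup\rho,0)$, where $x$ is a state of $G$. Write
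\[
C^+=I\oplus B\oplus B',
\]
where $I$ is spanned by the unpaired elements, and the pairing is an isomorphism $\beta\colon B\to B'$.

We claim that the component $B\to B'$ of $\del$ is invertible. It is a power series, so it suffices to treat its constant term, which we write as $\beta(1+\nu)$. Each term of $\nu$ is a rectangle killed by $\psi$ and not contained in $H_0$, followed by a pairing rectangle taken backwards. So a term of $\nu^r$ gives a domain which is supported on $H_0\cup V_0$ and the block, and which vanishes at $X'$ and $X''$. The only periodic domain with these properties is zero, so there are finitely many such domains. But the sum of the values of this domain outside $H_0$ is at least $r$. Hence $\nu$ is nilpotent, and the claim follows.

Over the power series ring, then, $B\oplus\del B$ is a complement to $I$. It is closed under $\del$, and is contracted by $\del b\mapsto b$. So $C^+$ is homotopy equivalent to the quotient, which is the group $I$ with some operator $\del_I$ satisfying (\ref{eq:curv}).

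Let $D$ be a domain from $x$ to $y$ in $G$. Subdivide it, and subtract $D(X)H_0$. This gives a domain from $x\cup\rho$ to $y\cup\rho$ which vanishes at $O_0$, has index $\mu(D)$, and is sent to $D$ by $\psi$. So the gradings and positions on $I$ agree with those on $C(G)$, up to a shift. Since $\del_I$ has degree $-1$, its monomials are positive domains of index one. That is,
\[
\del_Ix=\sum c(R)z^Ry
\]
for some integers $c(R)$ attached to the empty rectangles of $G$. By Theorem \ref{thm:signs}, it only remains to show that every $c(R)$ is $\pm1$.

If $R$ has width one, let $R'$ be the rest of its column. Then (\ref{eq:curv}) gives $c(R)c(R')=-1$. If $R$ is wider, let $p$ be the point of $x$ on the first vertical circle through the interior of $R$. Let $R'$ be the rectangle of width one from the NW corner of $R$ up to $p$. The L-shaped domain $R+R'$ has exactly one other decomposition $R_1+R_2$, and both $R_1$ and $R_2$ are narrower than $R$. Now (\ref{eq:curv}) gives $c(R)c(R')=-c(R_1)c(R_2)$, and we conclude by induction on the width.
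\end{proof}

\section{Moving the marks}

In a move between marked diagrams, the marks travel with their markings, and the new $O$ of a stabilization is unmarked.

\begin{lem}\label{lem:moves}
Any two marked diagrams of the same link are related by commutations, stabilizations and inverse stabilizations.
\end{lem}

\begin{proof}
Suppose that some $O$ is next to an $X$ in its row or column. To \emph{contract} it, delete its row and column, and put an $X$ where the row and the column that have lost an $X$ meet. We allow this only when the result is a grid diagram.

Contracting an unmarked $O$ is a composite of our moves. Suppose the neighbouring $X$ is in its row. This row commutes with any adjacent row, so we may slide it until the $O$ is directly above the $X$ of its column. Now the column commutes with any adjacent column, so we may slide it until the $O$ is directly to the right of the $X$ of its row. The result is a stabilization of the contracted diagram. If the neighbouring $X$ is in the column, do the two slides in the other order.

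Next we move a mark. Let $O_a$ and $O_b$ lie in the row and the column of the same $X$. Form the stabilization $G^+$ at this $X$, and put the mark of that component on $O_0$. Slide the column of $O_0$ until it is next to the column of $O_a$, and contract $O_a$. We get back $G$, with the mark in the place of $O_a$. If instead we slide the row of $O_0$ next to the row of $O_b$ and contract $O_b$, we get back $G$ with the mark in the place of $O_b$. So a mark can be moved anywhere along its component.

By Cromwell's theorem \cite{Cro} (see also \cite[Chapter 3]{OSS}), two diagrams of the same link are related by the usual commutations, stabilizations and destabilizations. Every destabilization is a contraction. Before performing it, we move the mark off the contracted $O$ if necessary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inv}]
By Lemma \ref{lem:moves}, we need only consider one commutation or one stabilization. Theorems \ref{thm:comm} and \ref{thm:stab} supply the hypotheses of Theorem \ref{thm:lifting}. Corollary \ref{cor:filtered} then gives an equivalence which respects the maps $U_i$ and the coordinates $j_i$ of the marks. So it restricts to the hat versions.

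It respects the degree and the Alexander filtrations up to an overall shift. This shift carries the finite, non-empty set of gradings supporting $\wh{HFL}(L)$ to itself, since $\wh{HFL}(L)$ is a multi-graded invariant \cite{MOST}. So the shift is zero.
\end{proof}

The paper \cite{MS} also allows a square to contain both an $O$ and an $X$. Such a square is removed by one stabilization. To cover this move, count the square twice in the test set, once for each marking. Let $\psi$ send the SW square of the block, which now holds the old $O$, to the copy belonging to that $O$. The proofs of Theorems \ref{thm:rigid} and \ref{thm:stab} then apply as written.

\chapter{Anything goes}\label{ch:univ}

We now hide an arbitrary finite complex inside a grid complex. We first draw a family of rectangles in the plane, and then build a knot around it whose markings forbid every other move. Independence complexes play a comparable part in extreme Khovanov homology \cite{GMS}, where the graphs that occur are restricted. Here every graph will be available.

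\section{Independence complexes}

The \emph{independence complex} $\Ind(Q)$ of a finite graph $Q$ has as simplices the non-empty sets of pairwise non-adjacent vertices. Every finite CW complex is homotopy equivalent to some $\Ind(Q)$. Indeed, replace it by a simplicial complex, and let $Q$ have the simplices as vertices, two being adjacent if neither contains the other. Then $\Ind(Q)$ is the barycentric subdivision.

\begin{thm}\cite[Theorem 11]{Cso}\label{thm:csorba}
Replacing an edge of a graph by a path with three new interior vertices suspends the independence complex, up to homotopy.
\end{thm}

Fix a graph $Q$ with vertices $1,\dots,m$, and let $Q'$ be obtained by subdividing every edge in this way. It suffices to realize a suspension of $\Ind(Q')$.

\section{A graph made of rectangles}

Write $[p,q]$ for the rectangle in $\R^2$ with SW corner $p$ and NE corner $q$. Let $\delta=1/10$. For each vertex $a$ of $Q$, put
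\[
p_a=(a-\delta,a-\delta),\qquad q_a=(a+\delta,a+\delta).
\]
For each edge $ac$ with $a<c$, put $\eta=3^{a-c}\delta$ and
\[
p_{ac}=(c-\delta-2\eta,\ a+\delta+\eta),\qquad q_{ac}=(c-\delta-\eta,\ a+\delta+2\eta).
\]
Let $x_\varnothing$ be the set of all these points. No two share a coordinate line. Our rectangles are the squares $[p_a,q_a]$ and, for each edge, the three rectangles
\[
[q_a,p_{ac}],\qquad[p_{ac},q_{ac}],\qquad[q_{ac},p_c].
\]
These are a horizontal strip, a small square and a vertical strip. Say that two rectangles \emph{clash} if the NE corner of one is the SW corner of the other. The graph of clashes is $Q'$. Let $\mc U$ be the union of all the rectangles.

We group the rectangles into \emph{fans}. The horizontal strips starting at one point $q_a$ form a fan, as do the vertical strips ending at one point $p_c$. Each square is a fan by itself. After a translation, and a half turn in the vertical case, a fan is a staircase made of the rectangles $[0,n_i]$. Here $n_i=(w_i,h_i)$, with $w_i$ increasing and $h_i$ decreasing. We call $0$ the \emph{apex}.

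Distinct fans meet in only two ways. They may touch at the common corner of a clash. Or the horizontal fan of $a$ may cross the vertical fan of some $c>a$, near the point $(c-\delta,a+\delta)$. With $\eta=3^{a-c}\delta$, the strips which take part in this crossing have thickness at most $\eta/3$. The strips and the small square of the edge $ac$, if there is one, stay away from it. So near a crossing, $\mc U$ is a plus sign. A rectangle in a plus sign cannot reach into both a horizontal and a vertical arm. It follows that every rectangle contained in $\mc U$ lies in a single fan.

Let $S$ be an independent set of $Q'$, possibly empty. We define a set of points $x_S$ by modifying $x_\varnothing$ in each fan. If the rectangles of the fan which belong to $S$ have indices $i_1<\dots<i_r$, with $r\geq1$, we replace the apex and the points $n_{i_1},\dots,n_{i_r}$ by
\[
y_0=(0,h_{i_1}),\qquad y_l=(w_{i_l},h_{i_{l+1}})\quad(0<l<r),\qquad y_r=(w_{i_r},0).
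\]
Since $S$ is independent, no point is replaced twice. The set $x_S$ occupies the same coordinate lines as $x_\varnothing$, and each new point lies in only one fan.

\begin{lem}\label{lem:fans}
The rectangles in $\mc U$ with SW and NE corners in $x_S$ are empty, and there is exactly one from $x_S$ to each $x_{S\cup e}$, where $e\notin S$ and $S\cup e$ is independent. The rectangles in $\mc U$ with NW and SE corners in $x_S$ are empty, and there is exactly one from each $x_{S\setminus e}$ to $x_S$, where $e\in S$. There are no others.
\end{lem}

\begin{proof}
We work in one fan. A rectangle in the positive quadrant lies in it exactly when its NE corner is at most some $n_i$ in both coordinates. The points of $x_S$ in the fan are the $y_l$, or the apex if $r=0$, and the $n_i$ with $i\notin\{i_1,\dots,i_r\}$. The exception is that the apex or some $n_i$ is missing when a rectangle clashing at that point belongs to $S$.

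The $y_l$ descend from left to right, and so do the $n_i$. So a SW--NE pair consists of the apex and some $n_i$, or of $y_l$ and some $n_i$ with $i_l<i<i_{l+1}$, where $i_0=0$ and $i_{r+1}=\infty$. Such a pair is present exactly when the $i$th rectangle can be added to $S$. The rectangle it spans is empty and performs this addition.

A NW--SE pair which includes some $n_i$ spans a rectangle leaving the fan. The pair $y_l,y_{l'}$ with $l<l'$ spans a rectangle with NE corner $(w_{i_{l'}},h_{i_{l+1}})$. This lies in the fan only if $l'=l+1$. The rectangle is then empty, and corresponds to removing $i_{l+1}$.
\end{proof}

\section{Tying the knot}

Reflect the whole picture in a vertical line, so that the rectangles of Lemma \ref{lem:fans} now run from $x_S$ to $x_{S\setminus e}$. Rescale it into the box $(0.1,0.2)\times(0.3,0.4)$ in the torus $(\R/\Z)^2$.

Let $I\subset\R/\Z$ be the set of all coordinates of points of $x_\varnothing$, and let $x^T$ be the reflection of $x_\varnothing$ in the diagonal. Then $x_S\cup x^T$ has one point on each horizontal and each vertical circle with coordinate in $I$. These circles cut the torus into \emph{cells}, and $\mc U$ is a union of cells.

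We now write down some finite strings of numbers in $(\R/\Z)\setminus I$.
\begin{enumerate}
\item For each cell not contained in $\mc U$, take a string $(t,t')$ which is a point of that cell.
\item For each component $(u,v)$ of $(\R/\Z)\setminus I$, take the two strings
\[
(u+2\epsilon,\ v-\epsilon,\ u+3\epsilon)\qquad\text{and}\qquad(v-3\epsilon,\ u+\epsilon,\ v-2\epsilon).
\]
\end{enumerate}
Join all the strings into a cyclic sequence $t_1,\dots,t_N$, inserting one number from $(0.5,0.6)$ between successive strings. Choose all the numbers to be distinct. Choose $\epsilon$ so small that each component $(u,v)$ is longer than $6\epsilon$, and that all numbers other than those in (2) are further than $3\epsilon$ from $I$.

Place an $O$ at each point $(t_k,t_k)$ and an $X$ at each point $(t_k,t_{k+1})$. The numbers $t_k$ cut the circle into arcs, each containing at most one element of $I$. Choose one number in each arc that contains none, and let $I'$ be the set of these. Draw horizontal and vertical circles at $I\cup I'$. This is a grid diagram $G$. It presents a knot $K$, because the sequence is a single cycle.

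No marking lies in $\mc U$. For the $X$ markings from (1) this holds by choice. Every other marking lies in a cell meeting the diagonal, or has a coordinate in $(0.5,0.6)$. For each independent set $S$ we have a state
\[
\wh x_S=x_S\cup x^T\cup\{(l,l):l\in I'\}.
\]

\begin{lem}\label{lem:blocked}
Let $R$ be a rectangle on the torus with two opposite corners in $\wh x_S$, which is not contained in $\mc U$. Then $R$ contains a marking. If the two corners are its NW and SE corners, then $R$ contains an $X$.
\end{lem}

\begin{proof}
If both corners lie in $x_S\cup x^T$, then $R$ is a union of cells. One of them is not in $\mc U$, and it contains an $X$ by (1). So assume that one corner is $(l,l)$, with $l\in I'$. If it is the SW or NE corner, then $R$ contains the adjacent diagonal square, which holds an $O$.

Suppose it is the NW or SE corner. If the opposite corner is also on the diagonal, then $R=J\times J'$ for two complementary arcs $J$ and $J'$. The cyclic sequence passes at some step from $J$ to $J'$, and that step is an $X$ in $R$.

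Otherwise the opposite corner has both coordinates in $I$. Let $(u,v)$ be the component of $(\R/\Z)\setminus I$ containing $l$. By our choice of $\epsilon$ we have $u+\epsilon<l<v-\epsilon$. If $(l,l)$ is the SE corner, then $R$ contains $[u,l]\times[l,v]$. This contains one of the $X$ markings $(u+\epsilon,v-2\epsilon)$ and $(u+2\epsilon,v-\epsilon)$. If $(l,l)$ is the NW corner, then $R$ contains $[l,v]\times[u,l]$. This contains one of the $X$ markings $(v-\epsilon,u+3\epsilon)$ and $(v-3\epsilon,u+\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
Choose $Q$ with $\Ind(Q)\simeq Y$, and build $G$ as above. Let any $O$ be $O_1$. The associated graded chain complex of $\wh{\mc X}(G)$ is spanned by the pairs $(x,j)$ with $j\geq0$. Its differential counts empty rectangles avoiding $O_1$ and all the $X$ markings.

A rectangle leaving $(\wh x_S,0)$ cannot contain an $O$, as it would make $j$ negative. A rectangle entering $(\wh x_S,0)$ has its NW and SE corners in $\wh x_S$. By Lemma \ref{lem:blocked}, all rectangles of either kind lie in $\mc U$. By Lemma \ref{lem:fans}, the pairs $(\wh x_S,0)$ therefore span a direct summand, with
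\[
\del(\wh x_S,0)=\sum_{e\in S}\pm(\wh x_{S\setminus e},0).
\]
They all lie in one Alexander grading $a$.

A non-empty moduli space between objects of equal Alexander grading requires a positive domain avoiding the $X$ markings. Such a domain is a composite of empty rectangles. So the cells $e_S$ of the pairs $(\wh x_S,0)$ form a wedge summand $W$ of $\wh{\mc X}(K,a)$. Moreover, for each independent set $T$, the cells $e_S$ with $S\subset T$ form a subcomplex $W_T$.

The spectrum $W_\varnothing$ is a sphere $S^d$. For $T\neq\varnothing$, the chain complex of $W_T$ is a cube whose edges are all $\pm1$. It is acyclic, so $W_T$ is contractible. Now $W$ is the union of the $W_T$, and $W_T\cap W_{T'}=W_{T\cap T'}$. So $W$ is the homotopy colimit, over the poset of independent sets, of a diagram which is $S^d$ at $\varnothing$ and contractible elsewhere. This is the cofibre of the collapse map $\Ind(Q')_+\wedge S^d\to S^d$. Hence
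\[
W\simeq\Sigma^{d+1}\Ind(Q'),
\]
which by Theorem \ref{thm:csorba} is a suspension of $Y$.
\end{proof}

The statement about torsion in Corollary \ref{cor:torsion} needs no spectra. The states $\wh x_S$ also span a direct summand of the grid complex in which all markings are blocked. The homology of that complex is a sum of shifted copies of $\wh{HFK}(K;\Z)$. The summand is a shift of the augmented chain complex of $\Ind(Q')$, since the signs can be made standard by changing the signs of the states, by induction on $|S|$.

\chapter{Loose ends}

The spectrum of Manolescu and Sarkar is a link invariant, hat version included, and for knots it realizes every finite stable homotopy type as a summand. For this spectrum, that settles the questions about links and about the hat version raised in \cite{Thesis}. It also shows that the spectrum is not in general the wedge of Moore spectra prescribed by its homology. We have not used the construction of \cite{Thesis}, and we do not compare it with that of \cite{MS}.

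Two problems remain open here. First, \cite{Thesis} asks for two knots with the same knot Floer homology and different spectra. Theorem \ref{thm:univ} controls one summand and not the whole homology, so it does not produce such a pair. Second, we have followed \cite{MS} in blocking the marking $O_1$, and Theorem \ref{thm:rigid} depends on this. We do not construct a spectrum for the complex in which no marking is blocked; see \cite{Tao} for the first steps in that direction.

Finally, the knots of Chapter \ref{ch:univ} are very large. It would be good to know how small a knot can be if its Floer homology has torsion, or a non-zero $Sq^2$.

\end{document}
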